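\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Gluing Scherk towers in the three-sphere]{Gluing Scherk towers in the three-sphere:\\Super-polynomially many minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


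\begin{abstract}
Let $\cN(g)$ count the closed embedded minimal surfaces of genus $g$ in the round three-sphere, up to congruence. The best lower bound known to us is linear in $g$. We prove that $\cN(g)\ge\exp(g^c)$ for some $c>0$ and infinitely many $g$. The exceptional genera have arbitrarily small density when $c$ is small.

The surfaces are obtained by gluing Scherk towers along the double circles of Otsuki tori. Each tower can be given either of two phases, so the number of choices is exponential in the number of towers. The main work is to show that the number of handles need only be polynomial in the number of towers.
\end{abstract}

\maketitle

\section{Introduction}

Lawson~\cite{Law} proved that a closed orientable surface of any genus embeds minimally in the round sphere $\Sph^3$. Let $\cN(g)$, possibly infinite, be the number of congruence classes of closed connected embedded minimal surfaces of genus $g$. Then $\cN(0)=\cN(1)=1$ by~\cite{Alm,Bre}. Further surfaces have been found by reflection~\cite{KPS,CS}, by doubling~\cite{KY} and by desingularization~\cite{KW}. Ketover~\cite{Ket} proved that $\cN(g)\to\infty$. Karpukhin, Kusner, McGrath and Stern~\cite{KKMS} proved that the growth is at least linear, and we know of no better bound. This paper decides whether $\cN(g)$ is bounded by a polynomial. It is not.

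The idea comes from Chen's construction of singly periodic minimal surfaces in $\R^3$~\cite{Chen}, which builds on~\cite{Tra,CT}. There, saddle towers are placed over the vertices of a planar graph and glued along their wings, and each tower has a \emph{phase}, namely its position along its axis. Phases $0$ and $\pi$ are compatible with a common mirror plane. They affect the balance of the graph only through forces that are exponentially small in the edge lengths, so a rigid graph accepts every assignment of these two phases~\cite[Theorem~1]{Chen}. We use this freedom for counting.

Two things are needed to do so in $\Sph^3$. The first is a supply of rigid graphs with many vertices. We take the profile curves of the rotationally invariant immersed minimal tori of Otsuki~\cite{Ots,HL}. The second is control of the genus. Gluing works when every tower has sufficiently many handles, and a threshold obtained by compactness would give no bound on $\cN(g)$. Our main result (Theorem~\ref{thm:count} below) rests on the following fact: \emph{for these graphs, the threshold is polynomial in the number of vertices}.

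\begin{example}\label{ex:smoothing}
A mirror sphere cuts each of our surfaces along a smoothing of the graph. A crossing can be smoothed in two ways, and the phase of the tower over it selects one of them. We will see that every smoothing with one prescribed reflection symmetry occurs. \qed
\end{example}

\begin{remark}
Desingularization along circles by Scherk towers is due to Kapouleas~\cite{Kap97}. The closest earlier construction in $\Sph^3$ is that of Kapouleas and Wiygul~\cite{KW}, who desingularize Clifford tori and also have a binary choice in the alignment of the towers. Kapouleas has announced a general theorem for a fixed immersed surface~\cite{Kap11}; we do not use it. A fixed surface has a fixed number of towers, so the choice of their phases and numbers of handles gives only polynomially many surfaces. Our comparison of boundary conditions on a hemisphere is a quantitative version of an argument of Montiel and Ros~\cite{MR}.
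\end{remark}

Section~\ref{sec:result} describes the graphs and states the results. Section~\ref{sec:examples} gives examples and records what is left open. The construction is carried out in Section~\ref{sec:proof}, and the appendix proves the rigidity of the graphs.

\section{Main result}\label{sec:result}

\subsection{The graphs}

We write the points of $\Sph^3$ as $(\sin r\,e^{\ii\vartheta},\cos r\,e^{\ii\varphi})$, so that the metric is $dr^2+\sin^2r\,d\vartheta^2+\cos^2r\,d\varphi^2$. The surface $r=R(\vartheta)$ is minimal if and only if $R$ is an extremal of $\int\cos R\,(R'^2+\sin^2R)^{1/2}d\vartheta$. For $0<a<\pi/4$, let $R_a$ be the extremal with $R_a(0)=a$ and $R_a'(0)=0$. It satisfies
\[
 R'^2=\sin^2R\,\Big(\frac{\sin^22R}{\sin^22a}-1\Big).
\]
It is even and periodic, of period $\Theta(a)$. It increases from $a$ to $\pi/2-a$ on $[0,\Theta/2]$, and its extrema are non-degenerate. The function $\Theta$ is analytic, with limits $\pi$ and $\sqrt2\pi$ at the two ends of $(0,\pi/4)$; see~\cite{Ots,HL}.

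Fix once and for all a compact interval $I\subset(0,\pi/4)$, not a point, on which $\Theta'\ne0$. Constants that depend only on $I$ are called \emph{absolute}.

\begin{definition}
A pair $(p,q)$ of coprime positive integers is \emph{admissible} if $2\pi p/q=\Theta(a)$ for some $a\in I$. We then write $R=R_a$, and let $\Gamma$ be the closed curve
\[
 \R/2\pi p\Z\ni\vartheta\mapsto(R(\vartheta),\ \vartheta\bmod2\pi).
\]
Rotating $\Gamma$ in $\varphi$ gives an immersed minimal torus, the \emph{Otsuki torus}.
\end{definition}

\begin{remark}[Notation]
Admissibility implies $q\ge3$. We write $A\lesssim B$ if $A\le q^CB$ for an absolute constant $C$. In particular, $A\gtrsim1$ means that $A$ is bounded below by a negative power of $q$.
\end{remark}

We regard $\Gamma$ as a graph whose vertices are its multiple points. Let $\cL$ be the linearization at $R$ of the mean curvature of the surfaces $r=R(\vartheta)$. It is an ordinary differential operator on $\R/2\pi p\Z$.

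\begin{proposition}\label{prop:graph}
For an admissible pair the following hold.
\begin{enumerate}
\item $\Gamma$ has $n=q(p-1)$ vertices, all double points. Their parameters are the numbers $\pi l/q$ with $p\nmid l$. At a vertex $v$, the branches have slopes $R'=\pm\kappa_v$, where $\kappa_v\gtrsim1$.
\item If $p\nmid j$, then $|R(\vartheta)-R(\vartheta+2\pi j)|\gtrsim D$, where $D$ is the distance from $\vartheta$ to the nearest zero of this difference.
\item For every even $h\in L^1$ there is a unique even $u$ with $\cL u=h$. It satisfies $\|u\|_{C^1}\lesssim\|h\|_{L^1}$.
\end{enumerate}
\end{proposition}

The last statement plays the role of rigidity. The proof is given in the appendix.

\subsection{Towers and phases}

For $0<\theta<\pi/2$ and $\sigma=\pm1$, Scherk's singly periodic minimal surface is the zero set of
\begin{equation}\label{eq:scherk}
 \Phi=\cos^2\theta\,\cosh\frac{Y}{\cos\theta}-\sin^2\theta\,\cosh\frac{X}{\sin\theta}-\sigma\cos Z.
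\end{equation}
Its four wings have directions $(\pm\sin\theta,\pm\cos\theta,0)$. Changing the sign of $\sigma$ translates it by $\pi$ along its axis. We call $\sigma$ the \emph{phase}.

\begin{definition}
A \emph{configuration} $(\sigma,k)$ assigns to each vertex $v$ of $\Gamma$ a phase $\sigma_v\in\{\pm1\}$ and a \emph{multiplicity} $k_v\in\{1,2\}$. Both are required to be invariant under the reflection $\vartheta\mapsto-\vartheta$.
\end{definition}

For fixed $k$ there are at least $2^{n/2}$ choices of $\sigma$. The multiplicities only serve to reach more genera.

\begin{theorem}[Gluing]\label{thm:glue}
There is an absolute constant $C_0$ with the following property. Let $(p,q)$ be admissible, $(\sigma,k)$ a configuration, and $m\ge q^{C_0}$ an integer. Then $\Sph^3$ contains a closed connected embedded minimal surface $M_{\sigma,k,m}$ of genus
\[
 1+m\sum_vk_v.
\]
It is invariant under $\vartheta\mapsto-\vartheta$, $\varphi\mapsto-\varphi$ and $\varphi\mapsto\varphi+2\pi/m$. Its Hausdorff distance to the Otsuki torus is $\lesssim m^{-1/3}$.
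\end{theorem}

\begin{theorem}[Congruence]\label{thm:congruence}
For fixed $p,q,k,m$, the number of $\sigma$ for which $M_{\sigma,k,m}$ is congruent to a given surface is $\lesssim m^6$.
\end{theorem}

\subsection{Counting}

\begin{theorem}\label{thm:count}
There is $c_0>0$ such that, if $g$ is large and $g-1$ has a divisor $d$ with $(\log g)^2\le d\le g^{c_0}$, then
\[
 \cN(g)\ge2^{d/5}.
\]
\end{theorem}

\begin{proof}
Fix $\rho$ in the interior of $\Theta(I)/2\pi$. For a large prime $q$, the pair $(\lfloor\rho q\rfloor,q)$ is admissible and $n\sim\rho q^2$. By the prime number theorem we can choose $q$ so that $n\le d\le2n$.

The vertex with parameter $\pi$ is fixed by $\vartheta\mapsto-\vartheta$. So there are invariant sets of vertices of every size from $0$ to $n$, and we can choose $k$ with $\sum k_v=d$. Put $m=(g-1)/d$. If $c_0$ is small, then $m\ge q^{C_0}$. Theorems~\ref{thm:glue} and~\ref{thm:congruence} give $\cN(g)\ge2^{d/4}g^{-C}$ with $C$ absolute, and the claim follows from $d\ge(\log g)^2$.
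\end{proof}

\begin{corollary}\label{cor:density}\leavevmode
\begin{enumerate}
\item For every large $g$ there is $g'\in[g,g+g^{c_0}]$ with $\cN(g')\ge\exp(g^{c_0}/10)$.
\item For every $\tau>0$ there is $c>0$ such that the genera with $\cN(g)<\exp(g^c)$ have upper density at most $\tau$.
\item $\log\cN(g)/\log g\to\infty$ along a set of density one.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $d=\lfloor g^{c_0}\rfloor$ and $g'\equiv1\pmod d$.

For (2), we use the upper bound sieve~\cite[Chapter~2]{HR}. If $0<\alpha<\beta\le1$ and $x$ is large, at most $Cx\alpha/\beta$ integers up to $x$ have no prime factor in $[x^\alpha,x^\beta]$, where $C$ is universal. Take $\beta=c_0/2$ and $\alpha$ small. If $\sqrt x\le g\le x$ and $g-1$ has such a factor $d$, then $g^\alpha\le d\le g^{c_0}$, so $\cN(g)\ge\exp(g^{\alpha/2})$.

Statement (3) follows from (2) by a diagonal argument.
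\end{proof}

\section{Examples}\label{sec:examples}

\addtocounter{example}{-1}
\begin{example}[continued]
Put $Z=0$ in~\eqref{eq:scherk}. If $\sigma=1$, the resulting curve misses the line $Y=0$, so it consists of two arcs, each joining the two wings on one side of that line. If $\sigma=-1$, it misses the line $X=0$ instead. These are the two smoothings of a crossing. In Section~\ref{ssec:congruence} we use them to tell the surfaces apart. \qed
\end{example}

\begin{example}
If $g=2^j+1$, then $g-1$ has a divisor between $g^{c_0}/2$ and $g^{c_0}$. So $\cN(g)\ge2^{g^{c_0}/10}$ for large $j$. \qed
\end{example}

\begin{example}[What is not covered]
If $g-1$ is prime, Theorem~\ref{thm:count} says nothing. The reason is that all our surfaces have a rotation of large order $m$ dividing $g-1$. We do not prove a super-polynomial bound for \emph{every} large genus. Nor do we compute $c_0$, or decide whether $\cN(g)$ is finite. \qed
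\end{example}

\section{Construction}\label{sec:proof}

Throughout this section $\eps=1/m$ and $m\ge q^{C_0}$. The absolute constant $C_0$ will be increased finitely many times, so that quantities $\lesssim\eps^{1/3}$ are as small as needed.

\subsection{Rescaling}

Put $(x,y,z)=m(r,\vartheta,\varphi)$ and multiply the metric by $m^2$. It becomes
\[
 dx^2+\sin^2(\eps x)\,dy^2+\cos^2(\eps x)\,dz^2 .
\]
We take $y$ modulo $2\pi m$ and $z$ modulo $2\pi$. This means that we work in the quotient by the rotation of order $m$. Let $g_r$ be the constant metric obtained by replacing $\eps x$ with $r$. Since $\eps x$ will stay in a fixed compact subset of $(0,\pi/2)$, all these metrics are uniformly comparable to the flat coordinate metric. We use the latter for distances and derivatives.

The mean curvature of an immersion $\iota=(x,y,z)$ has the form
\begin{equation}\label{eq:H}
 H(\iota)=A(\eps x,\nabla\iota)\,\nabla^2\iota+\eps B(\eps x,\nabla\iota),
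\end{equation}
where $A$ and $B$ are fixed smooth functions. Its mean curvature for $g_r$ is $H_r(\iota)=A(r,\nabla\iota)\nabla^2\iota$. For a function $f$ on a surface, $[f](P)$ denotes the $L^4$ norm of $f$ on the intrinsic unit ball centred at $P$.

The Otsuki torus becomes the graph $x=F_\infty(y):=mR(\eps y)$ over $(\R/2\pi pm\Z)\times(\R/2\pi\Z)$. The linearized mean curvature of graphs at $F_\infty$ is
\begin{equation}\label{eq:Linf}
 L_\infty=\alpha(\eps y)\,\partial_y^2+\beta(\eps y)\,\partial_z^2+\eps\alpha_1(\eps y)\,\partial_y+\eps^2\alpha_0(\eps y).
\end{equation}
The functions $\alpha,\beta,\alpha_0,\alpha_1$ and their derivatives have absolute bounds, and $\alpha,\beta$ have an absolute positive lower bound. Moreover $L_\infty(mu(\eps y))=\eps(\cL u)(\eps y)$.

\subsection{The towers}

Let $v=(r_v,\vartheta_v)$ be a vertex and $y_v=m\vartheta_v$. Define $\theta$ by $\tan\theta=\kappa_v/\sin r_v$. Then $\theta\gtrsim1$, and $\cos\theta$ has an absolute positive lower bound. Let $S_v$ be the surface~\eqref{eq:scherk} with $\sigma=\sigma_v$ and
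\[
 (X,Y,Z)=k_v\Big(\frac{x-mr_v}{\cos r_v},\ (y-y_v)\tan r_v,\ z\Big).
\]
It is minimal for $g_{r_v}$ and has $k_v$ periods in the quotient. Its unit normal $N$, Gauss curvature $K$ and Jacobi operator $J_v$ are taken with respect to $g_{r_v}$.

A direct computation in the coordinates $(X,Y,Z)$ gives, on the surface,
\begin{equation}\label{eq:K}
 |\nabla\Phi|=|K|^{-1/2}=\sin\theta\cos\theta\,\Big(\cosh\frac{X}{\sin\theta}+\cosh\frac{Y}{\cos\theta}\Big).
\end{equation}
Compare this with the higher derivatives of $\Phi$. It follows that $S_v$ meets every ball of some radius $\gtrsim1$ centred on it in a single graph, with derivatives $\lesssim1$. Hence the interior $W^{2,4}$ and Sobolev estimates hold on $S_v$ with constants $\lesssim1$.

Put $s=|y-y_v|$. Solving~\eqref{eq:scherk} for $X$ shows that there are absolute constants $s_0\ge1$ and $\delta>0$ with the following properties. The \emph{core} $\{s\le s_0\}$ is bounded. The part $\{s\ge s_0/2\}$ consists of four \emph{wings}, one for each half-edge at $v$. Each wing is a graph
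\[
 x=F_v(y,z)=T(y)+c+f_0(s,z),
\]
where $T$ is the tangent line at $v$ of the corresponding branch of $F_\infty$, and $c$ is a constant. Here $|c|\lesssim1$, and $f_0$ and its derivatives are $\lesssim e^{-4\delta s}$.

Let $\Delta_v$ be the principal part of~\eqref{eq:Linf} frozen at $v$. It is also the limit, along a wing, of the linearized mean curvature of graphs at $F_v$. We take $\delta$ so small that the decaying solutions of $\Delta_vw=0$ on a wing decay at least like $e^{-4\delta s}$.

Let $e_x$ be the first coordinate vector. Let $N_1,\dots,N_4$ be the limit normals of the wings, oriented towards increasing $x$. Opposite wings have the same $N_i$. If a vector field $\eta$ equals $b_is\,e_x$ on the $i$-th wing, then Green's formula gives
\begin{equation}\label{eq:green}
 \int_{S_v}\big(J_v\langle\eta,N\rangle\big)\,N\,dA=\gamma\sum_ib_iN_i .
\end{equation}
The number $\gamma$ lies between two positive absolute constants.

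\begin{lemma}\label{lem:tower}
Let $f$ be a function on $S_v$, even in $z$, with $[f]\le e^{-\delta s}$. Let $|b_i|\le1$, and assume that
\begin{equation}\label{eq:balance}
 \int_{S_v}fN\,dA=\gamma\sum_ib_iN_i .
\end{equation}
Then there is a vector field $\eta$ on $S_v$, symmetric under $z\mapsto-z$ and linear in $(f,b)$, such that $J_v\langle\eta,N\rangle=f$. On the core, $|\eta|+|\nabla\eta|+[\nabla^2\eta]\lesssim1$. On the $i$-th wing, for $s\ge s_0$,
\[
 \eta=(a_i+b_is+w_i)\,e_x,\qquad |a_i|\lesssim1,\qquad |w_i|+|\nabla w_i|+[\nabla^2w_i]\lesssim e^{-\delta s},
\]
where the $a_i$ are constants.
\end{lemma}

\begin{proof}
By subtracting cut-offs of the fields $b_is\,e_x$ and using~\eqref{eq:green}, we may assume that $b=0$. We first find a bounded solution of $J_v\phi=f$.

If $k_v=2$, split $f$ into a part that is periodic and a part that is antiperiodic under $Z\mapsto Z+2\pi$. If $k_v=1$, only the first part is present. Each part is determined by its restriction to $\{0\le Z\le\pi\}$. The Gauss map sends this piece conformally onto a hemisphere minus four boundary points. These points bound arcs of lengths $2\theta$ and $\pi-2\theta$, which correspond alternately to $Z=0$ and $Z=\pi$. On the hemisphere the equation reads
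\[
 (\Delta+2)\phi=f/|K| .
\]
By~\eqref{eq:K}, $|K|^{-1}\lesssim e^{Cs}$ with $C$ absolute. So the right-hand side has norm $\lesssim1$ in $L^t$ for some absolute $t>1$. It therefore also has norm $\lesssim1$ in the dual of $H^1$.

For the periodic part, the boundary condition is Neumann's. The kernel is spanned by the two horizontal components of $N$, and the right-hand side is orthogonal to it by~\eqref{eq:balance}. So there is a solution with $\|\phi\|_{H^1}\lesssim1$.

For the antiperiodic part, the condition is Dirichlet's on the union $E$ of two opposite arcs, and Neumann's on the other two. All four arcs have length $\gtrsim1$. Consider
\[
 Q(\phi)=\int|\nabla\phi|^2-2\phi^2
\]
on functions vanishing on $E$.

Let $\nu\ge0$ be the height function of the hemisphere, and $\zeta\ge0$ a bump function that meets the boundary only inside a Neumann arc. Then
\[
 Q(\nu+\lambda\zeta)=-2\lambda\int_{\partial}\zeta+\lambda^2Q(\zeta).
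\]
A suitable $\lambda\gtrsim1$ shows that the first eigenvalue of $Q$ is negative, with absolute value $\gtrsim1$.

Next let $\phi$ have mean zero. Write $\phi=l+\phi'$, where $l$ is a horizontal linear function and $\phi'$ is orthogonal to the constants and to all such functions. The next Neumann eigenvalue of $-\Delta$ is $6$, so $Q(\phi)=Q(\phi')\gtrsim\|\phi'\|_{H^1}^2$. On $E$ we have $l=-\phi'$. Hence
\[
 \|l\|_{H^1}\lesssim\|l\|_{L^2(E)}\lesssim\|\phi'\|_{H^1}
\]
by the trace inequality. So the second eigenvalue of $Q$ is $\gtrsim1$. We conclude again that there is a solution with $\|\phi\|_{H^1}\lesssim1$.

In both cases, Stampacchia's truncation argument gives $|\phi|\lesssim1$. Its constant does not depend on $E$, because it uses only the Sobolev inequality on the hemisphere. Extend $\phi$ to $S_v$ by reflection. Interior estimates give $|\nabla\phi|+[\nabla^2\phi]\lesssim1$, so on a wing $[\Delta_v\phi]\lesssim e^{-\delta s}$. Since $\phi$ is bounded, Fourier expansion in $z$ shows that it tends to a constant at the rate $e^{-\delta s}$, together with the stated derivatives.

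Finally, choose a field $\mathbf n$ that equals $N$ for $s\le s_0/2$ and $\pm e_x$ for $s\ge s_0$, with $\langle\mathbf n,N\rangle\gtrsim1$. Put $\eta=\phi\,\mathbf n/\langle\mathbf n,N\rangle$.
\end{proof}

Moving a tower in the $x$ direction changes the metric around it. The effect is measured by
\[
 h_v=\partial_rH_r(S_v)\big|_{r=r_v},\qquad |h_v|\lesssim e^{-4\delta s}.
\]
For every $r$, the integral over $S_v$ of the mean curvature vector for $g_r$ is the total flux through the wings. This flux vanishes, because the wings are asymptotic to two pairs of oppositely directed half-planes. Differentiating at $r_v$, where $H_{r_v}(S_v)=0$, gives
\begin{equation}\label{eq:noforce}
 \int_{S_v}h_vN\,dA=0 .
\end{equation}

\subsection{The initial surface}

After rescaling, each edge of $\Gamma$ corresponds to an interval of $y$ of length at least $\pi m/q$. On it, let $s$ be the distance to the nearer endpoint $v$. Fix a cut-off function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put
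\[
 \ell=m/2q,\qquad\chi_0=\chi(s/s_0),\qquad\chi_1=\chi(s/\ell).
\]
The \emph{initial surface} $M_0$ is the union of the cores of the $S_v$ and, over the part $s\ge s_0$ of each edge, of the graph of
\[
 F=F_\infty+\chi_1\,(c+f_0)-\chi_0\,(F_\infty-T).
\]
It is smooth and connected. It is invariant under $y\mapsto-y$ and $z\mapsto-z$. Each period of a tower contributes $-2$ to the Euler characteristic, so the lift of $M_0$ to $\Sph^3$ has genus $1+m\sum k_v$ once we know that it is embedded.

For $s\le\ell$ we identify $M_0$ with $S_v$, using the coordinates $(y,z)$ on the wings. There $F-F_v=(1-\chi_0)(F_\infty-T)$, so
\begin{equation}\label{eq:near}
 |\nabla^j(F-F_v)|\lesssim\eps s^{2-j},\qquad j=0,1,2 .
\end{equation}
For $s\ge2s_0$ we have
\begin{equation}\label{eq:far}
 |\nabla^j(F-F_\infty)|\lesssim e^{-2\delta s}+\eps^j,\qquad j=0,1,2 .
\end{equation}

\begin{lemma}\label{lem:chord}
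The intrinsic distance between points $P,P'\in M_0$ is $\lesssim|P-P'|$. In particular, $M_0$ is embedded.
\end{lemma}

\begin{proof}
Slide $P'$ along its branch until it has the same coordinate $y$ as $P$. This takes a path of length $\lesssim1+|P-P'|$. If the two points are then on different branches, Proposition~\ref{prop:graph}(2) shows that these branches cross within distance $\lesssim1+|P-P'|$. So the intrinsic distance is $\lesssim1+|P-P'|$, and it remains to treat $|P-P'|\le q^{-C}$ for a large absolute $C$.

Where $s$ exceeds a suitable power of $q$, different edges are at distance at least $1$, by Proposition~\ref{prop:graph}(2). Closer to a vertex $v$, no third branch is nearby, and $M_0$ is $C^2$-close to $S_v$ up to an error $\lesssim\eps$. There the claim follows from the graph property noted after~\eqref{eq:K}.
\end{proof}

Thus $M_0$ is two-sided. Both reflections preserve its normal, since they preserve the edge through $y=0$ and the direction $e_x$. On an edge we will orient the mean curvature by increasing $x$. This only multiplies the functions below by a sign on each edge.

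\subsection{The equation}

Put $\omega=e^{-\delta s}+\eps$. Let $\cX$ be the space of vector fields $\xi=(\xi^x,\xi^y,\xi^z)$ along $M_0$, and $\cY$ the space of functions on $M_0$, that are symmetric under both reflections. Their norms are
\[
 \|\xi\|_\cX=\sup\Big(\eps|\xi|+|\nabla\xi|+\frac{[\nabla^2\xi]}{\omega}\Big),\qquad
 \|f\|_\cY=\sup\frac{[f]}{\omega}.
\]
A translation of a tower by a distance of order $m$ has norm of order one. This is why we deform by vector fields and not by normal graphs.

Let $\iota_0$ be the inclusion of $M_0$, and put $\cH(\xi)=H(\iota_0+\xi)$ and $L=D\cH(0)$. We have $|\nabla^2\iota_0|\lesssim\omega$ and $\eps\le\omega$. So~\eqref{eq:H} shows that $\cH$ maps a ball of absolute radius in $\cX$ smoothly to $\cY$, with
\begin{equation}\label{eq:quadratic}
 \|D\cH(\xi)-D\cH(\xi')\|\lesssim\|\xi-\xi'\|_\cX .
\end{equation}

We call a function $h$ \emph{negligible} if $[h]\lesssim\eps^{1/3}\omega$, and write $\equiv$ for equality up to a negligible function. Define $s_*$ by $e^{-\delta s_*}=\eps^{1/2}$. We use two regions.
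\begin{itemize}
\item In the \emph{near region} $s\le s_*$ we have $\omega\ge\eps^{1/2}$. So $h$ is negligible there if $[h]\lesssim\eps s_*^2$.
\item In the \emph{far region} $s\ge s_*$, $h$ is negligible if $[h]\lesssim e^{-2\delta s}+\eps^{4/3}$.
\end{itemize}

\begin{lemma}\label{lem:compare}
We have $\|\cH(0)\|_\cY\lesssim\eps^{1/3}$. If $\|\xi\|_\cX\lesssim1$, then
\begin{align}
 L\xi&\equiv J_v\langle\xi,N\rangle+\eps\,\xi^x\,h_v&&\text{in the near region of $v$},\label{eq:Lnear}\\
 L\xi&\equiv L_\infty(\xi^x-F_\infty'\,\xi^y)&&\text{in the far region}.\label{eq:Lfar}
\end{align}
\end{lemma}

\begin{proof}
In the near region, compare~\eqref{eq:H} at $M_0$ with $H_{r_v}$ at $S_v$. By~\eqref{eq:near}, the arguments $\eps x$, $\nabla\iota$ and $\nabla^2\iota$ differ by $\lesssim\eps s_*$. The term $\eps B$ and its linearization are $\lesssim\eps$. Since $S_v$ is minimal for $g_{r_v}$, the variation of $\nabla\iota$ and $\nabla^2\iota$ contributes $J_v\langle\xi,N\rangle$. The variation of $\eps x$ contributes $\eps\xi^xh_v$.

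In the far region, compare $M_0$ with the Otsuki torus. By~\eqref{eq:far} and $|F_\infty''|\lesssim\eps$, both $H$ and $L\xi$ change by $\lesssim e^{-2\delta s}+\eps^2$. The torus is minimal, so the tangential part of $\xi$ does not contribute.
\end{proof}

We will also use the following consequence. Let $\eta=(a+bs+w)e_x$ on a wing, with the bounds of Lemma~\ref{lem:tower}. Then
\begin{equation}\label{eq:tail}
 L_\infty(\chi_1w)\equiv\Delta_vw\equiv J_v\langle\eta,N\rangle\qquad\text{in the far region}.
\end{equation}
Indeed, for $s\le\ell$ the first two terms differ by $\lesssim\eps se^{-\delta s}\lesssim\eps^{4/3}$, and the last two by $\lesssim e^{-2\delta s}$. For $s\ge\ell$, all three are $\lesssim\eps^2$.

\subsection{Solving the linear problem}

\begin{proposition}\label{prop:inverse}
The operator $L$ has a right inverse $G\colon\cY\to\cX$ with $\|G\|\lesssim1$.
\end{proposition}

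\begin{proof}
Let $\|f\|_\cY\le1$. We construct $\xi$, linear in $f$, with $\|\xi\|_\cX\lesssim1$ and $L\xi\equiv f$. The error operator then has norm $\lesssim\eps^{1/3}$, and a Neumann series gives $G$.

Let $f_v$ be the part of $f$ supported in $\{s\le2s_*\}$ around $v$, and put $f_\infty=f-\sum f_v$. Then $[f_v]\lesssim e^{-\delta s}$ and $[f_\infty]\lesssim\eps$.

\smallskip\noindent\emph{Step 1: the towers.}
The vertical component of $\int f_vN$ vanishes by symmetry. The normals of two adjacent wings form a basis of the horizontal plane, with determinant $\gtrsim1$ in absolute value. So we can choose slopes $|b_i|\lesssim1$, linear in $f_v$, that satisfy~\eqref{eq:balance}. Let $\eta_v$ be given by Lemma~\ref{lem:tower}, and put $\xi_1=\sum\chi_1\eta_v$. After averaging over $y\mapsto-y$, which preserves this form, we have $\xi_1\in\cX$ and $\|\xi_1\|_\cX\lesssim1$.

On each half-edge put $f'=L_\infty(\chi_1(a+bs))$, and put $f'=0$ on the cores. Then $|f'|\lesssim\eps$. We claim that
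\[
 L\xi_1\equiv\sum f_v+f' .
\]
In the near region this follows from~\eqref{eq:Lnear}, because $f'$ and $\eps\xi_1^xh_v$ are negligible there. In the far region it follows from~\eqref{eq:Lfar} and~\eqref{eq:tail}.

\smallskip\noindent\emph{Step 2: the torus.}
Regard $f_\infty-f'$ as a function on the immersed Otsuki torus, equal to zero for $s<s_0$. We solve
\[
 L_\infty(\psi_0+\psi_1)=f_\infty-f',
\]
where $\psi_0$ is independent of $z$ and $\psi_1$ has mean zero in $z$.

The mean in $z$ of the right-hand side is $\eps h(\eps y)$, where $h$ is even and $\|h\|_{L^1}\lesssim1$. Proposition~\ref{prop:graph}(3) gives $\psi_0=mu(\eps y)$. Together with the equation, it yields
\[
 \eps|\psi_0|+|\psi_0'|\lesssim1,\qquad[\psi_0'']\lesssim\eps .
\]
For $\psi_1$, fix $y_0$ and a small absolute $\lambda>0$. Multiply the equation by $e^{-\lambda\operatorname{dist}(y,y_0)}\psi_1$ and integrate. The Poincar\'e inequality in $z$ absorbs the terms of order $\lambda$ and $\eps$ in~\eqref{eq:Linf}. This gives uniqueness, hence existence, and a local $H^1$ bound. Interior estimates then give
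\[
 |\psi_1|+|\nabla\psi_1|+[\nabla^2\psi_1]\lesssim\eps .
\]

\smallskip\noindent\emph{Step 3: moving the towers.}
Let $u_\pm$ be the values of $u$ at $v$ on the branches with slopes $\pm\kappa_v$. Define $U_v=(U^x,U^y,0)$ by
\[
 U^x\mp\kappa_vU^y=u_\pm .
\]
Then $|U_v|\lesssim1$. On each half-edge at $v$, define a field $\bar\xi$ by
\[
 \bar\xi^y=mU^y\chi_1,\qquad\bar\xi^x=\psi_0+F_\infty'\,\bar\xi^y,\qquad\bar\xi^z=0 .
\]
For $s\le\ell$, Taylor expansion at $y_v$ gives
\[
 \bar\xi=mU_v+\big(t_\pm(y-y_v)+\varrho\big)e_x,
\]
where $|t_\pm|\lesssim1$ and
\[
 |\varrho|\lesssim\eps s^2,\qquad|\varrho'|\lesssim\eps s,\qquad[\varrho'']\lesssim\eps .
\]
Since $\psi_0$ is $C^1$ through the vertex, the number $t_\pm$ is the same on the two half-edges of a branch. The slopes $b_i$ of the functions $t_\pm(y-y_v)$ are therefore opposite on opposite wings, so $\sum b_iN_i=0$.

By~\eqref{eq:noforce}, Lemma~\ref{lem:tower} applies to these slopes and the function $-U^xh_v$. It gives a field $\eta_v'$ with
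\[
 J_v\langle\eta_v',N\rangle=-U^xh_v,\qquad
 \eta_v'=\big(a'+t_\pm(y-y_v)+w'\big)e_x\quad\text{on the wings}.
\]
Put $\xi_2=mU_v+\eta_v'$ on the core at $v$, and on each half-edge put
\[
 \xi_2=\bar\xi+\big(\chi_1(a'+w')+(1-\chi_0)\psi_1-\chi_0\varrho\big)e_x .
\]
The two definitions match, and $\|\xi_2\|_\cX\lesssim1$ after symmetrization.

In the near region, $\xi_2=mU_v+\eta_v'+(1-\chi_0)(\varrho+\psi_1)e_x$. Constant fields are annihilated by $J_v\langle\cdot,N\rangle$, and the last term has a negligible effect. So~\eqref{eq:Lnear} gives
\[
 L\xi_2\equiv J_v\langle\eta_v',N\rangle+U^xh_v=0\equiv f_\infty-f' .
\]
In the far region,~\eqref{eq:Lfar} gives
\[
 L\xi_2\equiv L_\infty(\psi_0+\psi_1)+L_\infty(\chi_1a')+L_\infty(\chi_1w') .
\]
The second term is $\lesssim\eps^2$. The third is negligible by~\eqref{eq:tail} and the decay of $h_v$. Hence $L\xi_2\equiv f_\infty-f'$ everywhere, and $\xi=\xi_1+\xi_2$ satisfies $L\xi\equiv f$.
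\end{proof}

\subsection{Existence and embeddedness}

Consider the map $f\mapsto f-\cH(Gf)$. By Lemma~\ref{lem:compare}, Proposition~\ref{prop:inverse} and~\eqref{eq:quadratic}, it is a contraction of a ball in $\cY$ of radius $\lesssim\eps^{1/3}$, provided that $C_0$ is large. Its fixed point gives a field $\xi=Gf$ with
\begin{equation}\label{eq:xi}
 \cH(\xi)=0,\qquad|\xi|\lesssim\eps^{-2/3},\qquad|\nabla\xi|\lesssim\eps^{1/3}.
\end{equation}
The map $\iota_0+\xi$ is an immersion of class $W^{2,4}$ with zero mean curvature. Its image is therefore locally a smooth minimal surface.

Suppose that $P$ and $P'$ have the same image. Then Lemma~\ref{lem:chord} gives
\[
 |P-P'|\le|\xi(P)-\xi(P')|\lesssim\eps^{1/3}|P-P'|,
\]
so $P=P'$. Let $M_{\sigma,k,m}$ be the lift of the image to $\Sph^3$. It is embedded and connected, and it has the genus and the symmetries of the lift of $M_0$. The distance estimate follows from~\eqref{eq:xi}. This proves Theorem~\ref{thm:glue}.

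\subsection{Congruence}\label{ssec:congruence}

Fix $p,q,k,m$ and write $M_\sigma=M_{\sigma,k,m}$. In the mirror $\{z=0\}$, let $D_v$ be the disk of radius $mq^{-C}$ around a vertex $v$. By Proposition~\ref{prop:graph}, we can choose the absolute constant $C$ so that the disk of twice this radius meets only the two branches through $v$. These branches cross $\partial D_v$ almost orthogonally.

By symmetry and embeddedness, $M_\sigma\cap\{z=0\}$ is the image of $M_0\cap\{z=0\}$. The displacement~\eqref{eq:xi} is much smaller than the radius of $D_v$. So $M_\sigma\cap D_v$ consists of two arcs. They pair the four half-edges in the way determined by $\sigma_v$ in Example~\ref{ex:smoothing}.

We claim that there is $\lambda\gtrsim1$ with the following property: if $\Psi\in O(4)$ lies within $\lambda/m$ of the identity and $\Psi(M_\sigma)=M_{\sigma'}$, then $\sigma=\sigma'$.

The vertical component of the normal of $M_0$ is $\lesssim|z|$. The function $\xi^z$ vanishes on the mirror, so $|\xi^z|\lesssim\eps^{1/3}$. Hence the vertical component of the normal of $M_\sigma$ is $\lesssim|z|+\eps^{1/3}$. Join $\Psi$ to the identity by a shortest path $\Psi_t$. In the rescaled metric, $\Psi_t$ moves points by at most a fixed multiple of $\lambda$. For a small enough $\lambda\gtrsim1$, every $\Psi_t(M_\sigma)$ is therefore transverse to $D_v$. It is also transverse to $\partial D_v$, near which it is $C^1$-close to the Otsuki torus. The pairing of the four endpoints cannot change with $t$, so $\sigma_v=\sigma_v'$. This proves the claim.

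The group $O(4)$ has dimension six, so it is covered by $\lesssim m^6$ sets of diameter $\lambda/m$. Suppose that two isometries in the same set send a given surface to $M_\sigma$ and to $M_{\sigma'}$. Applying the claim to their quotient gives $\sigma=\sigma'$. This proves Theorem~\ref{thm:congruence}.

\appendix

\section{Rigidity of the graphs}

\begin{proof}[Proof of Proposition~\ref{prop:graph}]
The extrema of $R$ are non-degenerate, uniformly for $a\in I$. So $|R'(\vartheta)|$ is comparable to $|\sin(2\pi\vartheta/\Theta)|$, with absolute constants. Thus $R$ is a bi-Lipschitz function of $\cos(2\pi\vartheta/\Theta)$, and
\begin{equation}\label{eq:difference}
 |R(\vartheta)-R(\vartheta+2\pi j)|\quad\text{is comparable to}\quad
 \Big|\sin\frac{\pi jq}{p}\,\sin\frac{q(\vartheta+\pi j)}{p}\Big| .
\end{equation}
If $p\nmid j$, the first factor is at least $2/p$ in absolute value. This proves (2).

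The second factor in~\eqref{eq:difference} vanishes exactly when $\vartheta=\pi l/q$ with $l+jq\equiv0\pmod p$. For a given $l$, this determines $j$ modulo $p$, and $p\nmid j$ if and only if $p\nmid l$. So all multiple points are double. There are $2q(p-1)$ such values of $l$ modulo $2pq$, hence $q(p-1)$ vertices. At a vertex we have $\vartheta+2\pi j\equiv-\vartheta\pmod\Theta$, so the slopes are opposite. The parameter is at distance at least $\pi/q$ from the extrema $(\Theta/2)\Z$, so $\kappa_v\gtrsim1$. This proves (1).

For (3), we must solve the Neumann problem on $[0,\pi p]=[0,q\Theta/2]$. Up to a positive periodic factor, $\cL$ is a Sturm--Liouville operator with $\Theta$-periodic coefficients. Its kernel on $\R$ is spanned by $u_1=R'$ and $u_2=\partial_aR_a$. Their Wronskian is $\Theta$-periodic, and its absolute value has an absolute positive lower bound. Differentiating $R_a(\vartheta+\Theta(a))=R_a(\vartheta)$ in $a$ gives
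\[
 u_2(\vartheta+\Theta)=u_2(\vartheta)-\Theta'(a)\,u_1(\vartheta).
\]
So $u_1$ and $u_2$ have $C^1$ norms $\lesssim1$ on $[0,\pi p]$. By variation of constants, the solution of $\cL u=h$ with zero Cauchy data at $0$ has $C^1$ norm $\lesssim\|h\|_{L^1}$.

We have $u_2'(0)=0$. Differentiating $R_a'(q\Theta(a)/2)=0$ in $a$ gives
\[
 u_2'(\pi p)=-\frac q2\,\Theta'(a)\,R''(\pi p).
\]
This has absolute value $\gtrsim1$ by the choice of $I$. Hence exactly one multiple of $u_2$ corrects the boundary condition at $\pi p$, and its coefficient is $\lesssim\|h\|_{L^1}$.
\end{proof}

\end{document}
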